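\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem*{notation*}{Notation}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{Direction-dependent invasion and founder control\\ in spatial coordination games}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In a well-mixed population playing a coordination game, the initial frequencies decide which strategy takes over. Local interaction has been expected to remove this founder control, leaving a dominant strategy that wins from any positive density. We show that this expectation, stated by Durrett and Levin as a general principle and by Lanchier for games on the lattice, is false. We consider birth-death and death-birth updating on $\Z^d$, $d\ge2$, with large cubic neighborhoods. Our main result determines the phase diagram at weak selection, up to boundary layers of higher order. Between the two regions with a dominant strategy lies an open set of payoffs on which neither strategy can invade and the initial density decides the winner. We compute its width to leading order. On the same set, the model with rare mutations has at least two stationary distributions.
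\end{abstract}

\section{Introduction}

Many traits are advantageous only when they are common. Examples include toxin production in bacteria, warning signals and social conventions. The simplest model of this situation is a two-strategy coordination game, whose replicator equation has two stable states separated by an unstable one. The strategy that starts above its threshold frequency takes over, an outcome that ecologists call \emph{founder control}.

In a large spatial population, even a rare strategy is in the majority somewhere, and its fate depends on whether such patches grow. Durrett and Levin \cite{DL} argued on this basis that a bistable mean-field equation should give rise to a spatial model with a single stronger type, selected by the direction in which a front between the two types moves; see also Case 2 of the survey \cite{D09}. Lanchier \cite{L15} formulated this prediction for the birth-death game on $\Z^d$ with cubic neighborhoods of range $M$. He conjectured that in the bistable region there is a dominant strategy which wins from arbitrarily low density, and that it is the more selfish one, in a sense recalled below.

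Earlier rigorous results support this picture. Constant payoffs give the biased voter model, in which an advantageous type spreads linearly \cite{BG}. Lanchier \cite{L15} proved that there is a dominant strategy in several parts of the bistable region. Evilsizor and Lanchier showed that only the more selfish strategy is evolutionarily stable under best-response updating \cite{EL14}, and they studied death-birth updating in \cite{EL16}. For $d\ge3$, Durrett \cite{D14} used the voter model perturbation theory of \cite{CDP} to find the winner of a fixed bistable game, off a critical hyperplane, when selection is sufficiently weak. These results leave open whether the boundary between the two winners can have an interior.

In this work, we show that it can. For large $M$ and every $d\geq2$, under both update rules, there is an open set of payoffs on which the spatial model has founder control. The reason is that the payoffs at which a planar front stands still depend on the direction of the front. One strategy can then advance along the coordinate axes while the other advances along the diagonals, and a finite patch of either strategy is squeezed out.

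This mechanism is not new. It goes back to the eroders of Toom \cite{T}, and its relevance to robust bistability was pointed out by Bennett and Grinstein \cite{BeGr}. Liu, Guo and Evans \cite{LGE} observed direction-dependent balance of fronts in simulations of a quadratic contact process. Our contribution is to prove that it occurs in the standard lattice games, whose rules have all the symmetries of $\Z^d$. The effect cannot be seen in the reaction-diffusion limit, and it first appears in the third-order correction to the balance condition. To pass from fronts to the particle system, we adapt known tools: subsolutions in the manner of Fife and McLeod \cite{FM}, branching duals and block constructions as in \cite{DN,CDP}, and a multiscale argument of the type used by Fontes, Schonmann and Sidoravicius \cite{FSS}.

The paper is organized as follows. Section \ref{sec:model} defines the model and states the main result. Section \ref{sec:outline} outlines the proof through eight lemmas, and Section \ref{sec:main} derives the main result from them. Section \ref{sec:mutation} gives an application to equilibrium selection under mutation. The lemmas are proved in Section \ref{sec:proofs}.

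\begin{notation*}
We write $|\cdot|$ for the Euclidean norm and $\|\cdot\|$ for the supremum norm on $\R^d$. The constant $C$, which may change from line to line, and the constants implicit in $O(\cdot)$ depend only on $d$. The symbol $o(1)$ refers to the limit $M\to\infty$.
\end{notation*}

\section{Model of spatial coordination and statement of main result}\label{sec:model}

It is convenient to scale the lattice so that the interaction range is one. Each site $x\in M^{-1}\Z^d$ holds a player with strategy $\xi(x)\in\{-1,+1\}$. Its neighborhood $\mathcal N(x)$ consists of the sites $y$ with $0<\|y-x\|\le1$, and $kf(x)$ denotes the average of a function $f$ over $\mathcal N(x)$. The payoff to strategy $i$ against strategy $j$ is
\[
a(i,j):=1+w(2ij+bj+hi).
\]
Up to a positive factor, which affects at most the time scale, every positive payoff matrix with $a(+,+)+a(-,-)>a(+,-)+a(-,+)$ has this form with $w>0$. Here $w$ is the strength of selection, $h$ is an advantage to playing $+1$, and $b$ is a benefit from meeting a $+1$ player. We assume throughout that
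\[
0<w\le 1/24,\qquad |b|\le2,\qquad |h|\le1 .
\]
The condition on $b$ says that players do at least as well against their own strategy as against the other one.

The fitness of the player at $x$ is its average payoff,
\[
\phi(x):=1+w\big(2\xi(x)\,k\xi(x)+b\,k\xi(x)+h\xi(x)\big).
\]
Set $B_\pm:=k(\phi1_{\{\xi=\pm1\}})$. Site $x$ adopts strategy $\pm1$ at rate $B_\pm(x)/Z(x)$, where $Z$ depends on the update rule:
\begin{itemize}
\item \emph{Birth-death:} $Z:=1$. Players reproduce at rate equal to their fitness, and the offspring replaces a uniformly chosen neighbor. This is the model of \cite{L15} with positive payoffs.
\item \emph{Death-birth:} $Z:=B_++B_-$. Players die at rate 1 and are replaced by the offspring of a neighbor chosen in proportion to fitness.
\end{itemize}
In both cases $1/2\le Z\le2$. We write $\xi_t$ for the process, and we say that a strategy \emph{takes over} if every site eventually holds it forever.

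In a well-mixed population, the mean strategy $m$ follows the replicator equation
\[
m'=w(1-m^2)(2m+h),
\]
up to a time change in the death-birth case. The states $\pm1$ are stable, and their basins are separated by $-h/2$. The selfishness of strategy $i$ in the sense of \cite{L15} is $a(i,i)-a(-i,i)=2w(2+ih)$, so $+1$ is the more selfish strategy exactly when $h>0$.

For a unit vector $e\in\R^d$, define
\begin{equation}\label{eq:hstar}
h_*(e):=g(w,b)-\frac{128}{525}\,bw^3\sum_{i=1}^de_i^4 ,
\end{equation}
where $g(w,b)=-\frac65bw+O(w^2)$ is a polynomial, odd in $b$, that is constructed in Section \ref{sec:frontproof}. Let $h_-$ and $h_+$ be the minimum and maximum of $h_*$. They are attained on the axes and the main diagonals, in an order determined by the sign of $b$, and
\begin{equation}\label{eq:width}
h_+-h_-=\frac{128}{525}\Big(1-\frac1d\Big)|b|w^3 .
\end{equation}

\begin{theorem}\label{thm:main}
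Let $d\ge2$. There exist $w_0,C_0>0$ with the following property. For all $w_1\in(0,w_0)$ and $\varepsilon\in(0,1/2]$, there is an $M_0$ such that the statements below hold under both update rules whenever $M\ge M_0$, $w\in[w_1,w_0]$, $|b|\le2$ and $|h|\le1$.
\begin{enumerate}[(1)]
\item Suppose that $h_-+C_0w^4\le h\le h_+-C_0w^4$. If either strategy initially occupies finitely many sites, then it dies out almost surely. If the initial strategies are i.i.d.\ with mean $m$, then almost surely $+1$ takes over when $m\ge-h/2+\varepsilon$, and $-1$ takes over when $m\le-h/2-\varepsilon$.
\item Suppose that $h\ge h_++C_0w^4$. Then $+1$ takes over with positive probability from a single site, and almost surely from i.i.d.\ strategies with any mean $m>-1$.
\item Suppose that $h\le h_--C_0w^4$. Then $-1$ takes over with positive probability from a single site, and almost surely from i.i.d.\ strategies with any mean $m<1$.
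\end{enumerate}
\end{theorem}

By \eqref{eq:width}, the interval in (1) has positive length for every $b\neq0$ once $w$ is small. Since $M_0$ is uniform in the payoffs, for every sufficiently large $M$ there is a nonempty open set of payoff matrices with no dominant strategy. This disproves the conjecture of \cite{L15}, regardless of which strategy is proposed as the winner. The proposed identity of the winner also fails where there is one: for $b>0$ and small $w$ we have $h_++C_0w^4<0$, so (2) includes games in which the less selfish strategy takes over.

The theorem makes no claim about the two boundary layers of width $2C_0w^4$, or about short ranges such as $M=1$.

\section{Outline of proof of main result}\label{sec:outline}

Exchanging the names of the strategies replaces $(b,h)$ by $(-b,-h)$ and $h_*$ by $-h_*$. We therefore only develop estimates that favor $+1$.

\subsection{Duality}\label{sec:duality}

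A \emph{proposal} at $x$ is a triple $(y,z,u)$, where $y$ is uniform on $\mathcal N(x)$, $z$ is uniform on $\mathcal N(y)$, and $u$ is uniform on $(0,2)$. It is \emph{accepted} if $u\le a(\xi(y),\xi(z))$, in which case $x$ copies $y$. Under birth-death updating, each site receives single proposals at rate 2. Under death-birth updating, each site receives at rate 1 a list of independent proposals and uses the first accepted one. The list ends at the first proposal with $u\le1/2$, which is always accepted.

This construction has the required rates. It also preserves the order of configurations. Indeed, $a(+,j)$ is nondecreasing and $a(-,j)$ is nonincreasing in $j$. Thus a proposal accepted with outcome $+1$ remains so in any larger configuration, and one accepted with outcome $-1$ remains so in any smaller configuration.

At each update of $x$, draw arrows from $x$ to all sites $y,z$ in the proposals. The \emph{dual} of $(x,t)$ at time $s\le t$ is the set of sites reached by moving backward in time from $(x,t)$ to time $s$, where a path may follow or ignore each arrow that it meets. This is a system of branching and coalescing particles. Given the updates, $\xi_t(x)$ is determined by $\xi_s$ on the dual, and it equals $+1$ if $\xi_s$ equals $+1$ there. Ignoring coalescence gives the following bound.

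\begin{lemma}\label{lem:dual}
The probability that the dual of $(x,t)$ at time $0$ contains a site $y$ with $\|y-x\|\ge r$ is at most $e^{60t-r}$.
\end{lemma}
\begin{proof}Section \ref{sec:dualproof}.\end{proof}

\subsection{Planar fronts and intuition for main result}

Let $KU(x)$ be the average of $U:\R^d\to\R$ over $x+[-1,1]^d$. For $u\in\R$, define
\begin{equation}\label{eq:G}
\begin{split}
\G(u,U):=KU-u+w\big\{&2[K^2U-uK(U\,KU)]\\
&+b[K(U\,KU)-uK^2U]+h[1-uKU]\big\}.
\end{split}
\end{equation}
For large $M$, the local mean strategy in the birth-death game approximately solves $\partial_tU(x)=\G(U(x),U)(x)$. Limits of this kind are studied in \cite{HKR}; we prove the one-sided version that we need. Under death-birth updating the right side is divided by a positive function, so the two rules have the same standing fronts.

A front with normal $e$ sees the kernel only through the law of $X\cdot e$, where $X$ is uniform on $[-1,1]^d$. The variance of this law is $1/3$ for all $e$, but its fourth moment depends on $e$. The next lemma shows how this affects the balance between the strategies.

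\begin{lemma}[Standing front]\label{lem:front}
There is a constant $C_1>0$ such that for sufficiently small $w$ and every unit vector $e$, there is a smooth function $\Sigma:\R\to(-1,1)$ with
\[
\Sigma(0)=0,\qquad 0<\Sigma'\le2,\qquad |\Sigma''|\le C,\qquad|\Sigma(z)|\ge\tanh(|z|/2),
\]
for which $U(x):=\Sigma(\sqrt{6w}\,x\cdot e)$ satisfies $|\G(U(x),U)(x)|\le C_1w^5$ for all $x$ when $h=h_*(e)$.
\end{lemma}
\begin{proof}Section \ref{sec:frontproof}.\end{proof}

Set $q:=2C_1w^4$ and $C_0:=16C_1$. We call $e$ \emph{admissible} if
\[
h\ge h_*(e)+8q=h_*(e)+C_0w^4 .
\]
If $e$ is admissible, then so is $-e$, and we will see that a half-space of $+1$ players with normal $\pm e$ advances. One admissible direction is therefore enough to crush a slab of $-1$ players, and hence any finite patch. To make a finite patch of $+1$ players grow, we use all directions. Founder control occurs between these two thresholds.

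\subsection{From fronts to the particle system}

Fix $w_1$ and $\varepsilon$. Let $\eta$ be the minimum of $\varepsilon wq$ over $w\in[w_1,w_0]$, and set $c:=\eta/8$. All choices and estimates from now on are uniform in $w\in[w_1,w_0]$, in $b$ and $h$, and in admissible $e$.

A \emph{barrier} is a function $V(x,t)\le1-q$ that is $1$-Lipschitz in $x$, is Lipschitz in $t$ with $0\le\partial_tV\le\eta/4$, and has the following property. For all $x$, $t$ and $\rho>0$, all $u\in[-1,1]$ and all measurable $U:\R^d\to[-1,1]$,
\begin{equation}\label{eq:barrier}
U\ge V(\cdot,t)-\rho\ \text{ and }\ u\le V(x,t)+\rho\quad\Longrightarrow\quad\G(u,U)(x)\ge\eta-C_2\rho .
\end{equation}
Here $C_2$ is a constant, depending only on $d$, supplied by the next lemma.

\begin{lemma}[Barriers]\label{lem:barrier}
If $w_0$ is sufficiently small, the following functions are barriers:
\begin{enumerate}[(1)]
\item $V(x,t)=\Sigma(\sqrt{6w}\,x\cdot e+z_0+ct)-q$, for admissible $e$ and $z_0\in\R$;
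\item $V(x,t)=\min\{-h/2+\varepsilon/2+ct,\ 1-q\}$.
\end{enumerate}
\end{lemma}
\begin{proof}Section \ref{sec:barrierproof}.\end{proof}

Partition $\R^d$ into half-open cubic \emph{cells} of side $\theta$, where $1/\theta$ is an integer. Let $x_\Delta$ be the center of the cell $\Delta$, and let $\bar\xi(\Delta)$ be the average of $\xi$ over the sites in $\Delta$. We also view $\bar\xi$ as a step function on $\R^d$. For a half-open cube $\cR$ with integer corners, let $\xi^\cR_t$ be the process in which the sites outside $\cR$ are frozen at $+1$. Set
\[
L:=\lceil(\log M)^2\rceil .
\]
The cell averages stay above a barrier with high probability. Where the barrier is close to 1, the remaining $-1$ players reproduce subcritically and disappear altogether.

\begin{lemma}[Clearing]\label{lem:clear}
If $w_0$ is sufficiently small, there is a $\theta\le\min\{q,\varepsilon\}/4$, independent of $M$, for which the following holds. Suppose that $\cR\supseteq[-5L,5L]^d$ has side at most $L^2$, and that $L\le t\le L^2$. Let $V$ be a barrier with $V\ge1-2q$ on $[-4L,4L]^d\times[t-L,t]$. If $\bar\xi_0(\Delta)\ge V(x_\Delta,0)+\theta$ for all cells $\Delta\subseteq\cR$, then, uniformly in these data,
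\[
\P\big(\xi_t^\cR(x)=-1\text{ for some }\|x\|\le L\big)=o(1).
\]
\end{lemma}
\begin{proof}Section \ref{sec:clearproof}.\end{proof}

\subsection{Block construction}

For $x\in\Z^d$, \emph{block} $x$ is the cube $Lx+[0,L)^d$. A block is \emph{clean} if all its players use $+1$, and \emph{dirty} otherwise. Define
\[
\tau:=10+(4+5\sqrt d)/c,\quad T:=\tau L,\quad\Lambda:=\lceil130\tau\rceil,
\]
\[
H_e:=\{v\in\Z^d:\|v\|\le\Lambda,\ v\cdot e\ge1\}.
\]
Note that $\tau$ and $\Lambda$ do not depend on $M$. Sum the bound of Lemma \ref{lem:dual} over the $(ML)^d$ sites of a block. For large $M$, all $n\ge1$ and all $j\ge\Lambda n$, this gives
\begin{equation}\label{eq:cone}
\P\big(\text{within time $nT$, the dual of block $x$ meets a block $y$ with }\|y-x\|\ge j\big)\le e^{-Lj/2}.
\end{equation}

\begin{lemma}[Block event]\label{lem:block}
For admissible $e$, there are events $G_e(x,n)$, $x\in\Z^d$, $n\geq0$, with the following properties.
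\begin{enumerate}[(1)]
\item $G_e(x,n)$ depends only on the updates during $(nT,(n+1)T]$ in the blocks $y$ with $\|y-x\|\le\Lambda$. On this event, the dual of block $x$ stays in these blocks during that period.
\item $\P(G_e(x,n))\ge1-\delta_M$, where $\delta_M=o(1)$.
\item On $G_e(x,n)$, if all blocks in $x+H_e$ are clean at time $nT$, then block $x$ is clean at time $(n+1)T$.
\end{enumerate}
\end{lemma}
\begin{proof}Section \ref{sec:blockproof}.\end{proof}

Traced backward in time, dirty blocks thus behave like a branching random walk with a drift in direction $e$. An exponential first-moment bound turns this into a statement about long times.

\begin{lemma}[Advance of a half-space]\label{lem:moment}
There is a $\lambda\ge1$, independent of $M$, such that the following holds for large $M$. Let $e$ be admissible, $x\in\Z^d$ and $\ell\in\R$. If every initially dirty block $y$ satisfies $(y-x)\cdot e\le\ell$, then
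\[
\P(\text{block $x$ is dirty at time $nT$})\le e^{\lambda\ell-n},\qquad n\ge0 .
\]
In particular, if there is an admissible direction and the set of initially dirty blocks has Euclidean diameter at most $r$, then every block is dirty at time $nT$ with probability at most $e^{\lambda r-n}$.
\end{lemma}
\begin{proof}Section \ref{sec:momentproof}.\end{proof}

\subsection{Stability and invasion}

The last two lemmas describe the consequences of having one admissible direction, and of having all of them.

\begin{lemma}[Stability]\label{lem:stable}
Suppose that some direction is admissible and that $M$ is large. Then a finite set of $-1$ players dies out almost surely. Moreover, $+1$ takes over almost surely from i.i.d.\ strategies with mean $m\ge-h/2+\varepsilon$.
\end{lemma}
\begin{proof}Section \ref{sec:stableproof}.\end{proof}

\begin{lemma}[Invasion]\label{lem:invade}
Suppose that every direction is admissible and that $M$ is large. If the blocks $y$ with $|y|\le r$ are initially clean, then $+1$ takes over with probability tending to $1$ as $r\to\infty$, uniformly in the rest of the configuration.
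\end{lemma}
\begin{proof}Section \ref{sec:invadeproof}.\end{proof}

\section{Proof of main result}\label{sec:main}

\begin{proof}[Proof of Theorem \ref{thm:main}]
In case (1), a direction that minimizes $h_*$ is admissible. After the strategies are exchanged, a direction that maximizes the original $h_*$ is admissible. Lemma \ref{lem:stable} therefore applies to both strategies, which proves (1).

In case (2), every direction is admissible. Choose $r$ so that the probability in Lemma \ref{lem:invade} is at least $1/2$. A single $+1$ player can fill all the blocks with $|y|\le r$ through a finite sequence of updates of positive rate. The Markov property then shows that it takes over with positive probability.

If the initial strategies are i.i.d.\ with mean $m>-1$, then for every $r$ some translate of this set of blocks is almost surely clean. We condition on the initial configuration, apply Lemma \ref{lem:invade} at such a translate, and let $r\to\infty$. This proves (2), and (3) follows by exchanging the strategies.
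\end{proof}

\section{Application to equilibrium selection}\label{sec:mutation}

Rare mutations are often used to select one equilibrium of a coordination game; see Ellison \cite{E} for a model with local interaction. Suppose that, in addition to the dynamics above, each player switches to $\pm1$ at rate $\mu_\pm>0$. There are then no absorbing states. Nevertheless, on the infinite lattice and in the region of founder control, no equilibrium is selected.

\begin{theorem}\label{thm:mutation}
In case (1) of Theorem \ref{thm:main}, for every sufficiently large $M$ there is a $\mu_0>0$ such that for all $\mu_+,\mu_-\in(0,\mu_0)$, the process has translation-invariant stationary distributions $\nu_+$ and $\nu_-$ with
\[
\nu_+(\xi(0)=+1)\ge0.99,\qquad\nu_-(\xi(0)=-1)\ge0.99 .
\]
\end{theorem}

No relation between $\mu_+$ and $\mu_-$ is required. The proof uses two known results.
\begin{itemize}
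\item \emph{Toom's stability theorem} \cite{T}; see also \cite{SST}. Consider a monotone finite-range cellular automaton on $\{0,1\}^{\Z^d}$ that eliminates every finite set of zeros in finitely many steps. Start it from all ones, and set each space-time point to zero independently with probability $p$. Then the probability of a zero at a given point tends to $0$ as $p\to0$, uniformly in time.
\item \emph{Domination by product measures} \cite{LSS}. A finitely dependent family of events on a lattice, each of probability at least $1-\delta$, dominates an i.i.d.\ family whose density tends to 1 as $\delta\to0$, for a fixed range of dependence.
\end{itemize}

\begin{proof}
Fix an admissible $e$. Call $(x,n)$ good if $G_e(x,n)$ and $G_{-e}(x,n)$ both occur and there is no mutation in the space-time region on which they depend. The range of dependence of these events does not depend on $M$. Their probability can be made arbitrarily close to 1 by first taking $M$ large and then $\mu_0$ small.

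Consider the automaton that puts a one at $x$ if all points of $x+H_e$, or all points of $x+H_{-e}$, carried ones at the previous step. If its zeros lie in the slab $\{\alpha\le y\cdot e\le\beta\}$, then one step later they lie in $\{\alpha+1\le y\cdot e\le\beta-1\}$. It therefore eliminates finite sets of zeros.

By Lemma \ref{lem:block}, the clean blocks of the process started from all $+1$ dominate this automaton, with zeros inserted at the points that are not good. The two quoted results give $\P(\xi_{nT}(0)=+1)\ge0.99$ for all $n$. The process is attractive, so its law converges to a translation-invariant stationary distribution $\nu_+$ \cite[Chapter III]{Lig}. Exchanging the strategies gives $\nu_-$.
\end{proof}

\section{Proofs of lemmas}\label{sec:proofs}

\subsection{Proof of Lemma \ref{lem:dual}}\label{sec:dualproof}

A death-birth list has mean length 4. Under either rule, a site therefore emits on average at most 8 arrows per unit time, and the expected number of backward paths that follow $j$ arrows is at most $(8t)^j/j!$. Each arrow has length at most 2, so the probability in question is at most
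\[
\sum_{j\ge r/2}\frac{(8t)^j}{j!}\le e^{-r}\exp(8e^2t)\le e^{60t-r}.\tag*{$\square$}
\]

\subsection{Proof of Lemma \ref{lem:front}}\label{sec:frontproof}

We look for a profile satisfying $(\Sigma')^2=Q(\Sigma)$, where $Q$ is a polynomial in a variable $\sigma$. This reduces the problem to polynomial algebra. Write
\[
P:=1-\sigma^2,\qquad\la f\ra:=\int_{-1}^1f(\sigma)\,d\sigma ,
\]
and let primes on polynomials denote derivatives in $\sigma$. The proof has four steps.

\medskip\noindent\textbf{Step 1: Construct a formal solution.}
For such a profile and a polynomial $f$, the second derivative of $f(\Sigma)$ is $(Df)(\Sigma)$, where
\[
Df:=Qf''+\tfrac12Q'f' .
\]
By Taylor expansion, $K$ acts formally on functions of $\Sigma(\sqrt{6w}\,x\cdot e)$ as $1+wN$, where
\[
N:=\sum_{j\ge1}\kappa_jw^{j-1}D^j,\qquad\kappa_j:=\frac{6^j}{(2j)!}\,\E(X\cdot e)^{2j}.
\]
Since $\E X_i^2=1/3$ and $\E X_i^4=1/5$, we have
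\begin{equation}\label{eq:kappa}
\kappa_1=1,\qquad\kappa:=\kappa_2=\frac12-\frac15\sum_ie_i^4 .
\end{equation}
Put $r:=N\sigma$. With $u=U=\sigma$, the terms in \eqref{eq:G} become
\begin{align*}
KU&=\sigma+wr,\qquad K^2U=\sigma+2wr+w^2Nr,\\
K(U\,KU)&=\sigma^2+w(\sigma r+N\sigma^2)+w^2N(\sigma r).
\end{align*}
After division by $w$, the equation $\G=0$ reads
\begin{equation}\label{eq:formal}
\begin{split}
r+2\sigma P+h(P-w\sigma r)&+w\big[(4-2\sigma^2-b\sigma)r+(b-2\sigma)N\sigma^2\big]\\
&+w^2\big[(2-b\sigma)Nr+(b-2\sigma)N(\sigma r)\big]=0 .
\end{split}
\end{equation}
We solve it in formal power series
\[
Q=\sum_{n\ge0}Q_nw^n,\qquad h=\sum_{n\ge1}h_nw^n,
\]
with polynomials $Q_n$ divisible by $P^2$. Subscripts on $D$, $N$ and $r$ also denote coefficients of powers of $w$.

At order zero, $Q_0=P^2$ and $r_0=-2\sigma P$. At order $n\ge1$, the equation has the form
\[
\tfrac12Q_n'+h_nP=E_n ,
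\]
where the polynomial $E_n$ is determined by the earlier coefficients. If $Q_j$ is divisible by $P^2$, then $D_jf$ vanishes at $\pm1$ for every polynomial $f$. Hence $E_n(\pm1)=0$. The unique solution with $Q_n$ divisible by $P^2$ is
\[
h_n=\tfrac34\la E_n\ra,\qquad Q_n(\sigma)=2\int_{-1}^\sigma(E_n-h_nP).
\]
All coefficients are polynomials in $b$ and the $\kappa_j$. Equation \eqref{eq:formal} is preserved by $(\sigma,b,h)\mapsto(-\sigma,-b,-h)$, so uniqueness shows that each $h_n$ is odd in $b$.

\medskip\noindent\textbf{Step 2: Integrate the equation.}
For polynomials $f_1$ and $f_2$,
\begin{equation}\label{eq:skew}
\la f_1'\,Nf_2+f_2'\,Nf_1\ra=0 .
\end{equation}
To see this, first let $Q=P^2\tilde Q$ with $\tilde Q$ a polynomial that is positive on $[-1,1]$. Let $\Sigma$ be the corresponding profile, and put $F_i:=f_i(\Sigma)$. All derivatives of $F_i$ of positive order decay exponentially. Integration by parts gives
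\[
\la f_1'D^jf_2+f_2'D^jf_1\ra=\int_\R\big(F_1'F_2^{(2j)}+F_2'F_1^{(2j)}\big)\,dz=0,\qquad j\ge1 .
\]
The left side is a polynomial in the coefficients of $\tilde Q$, so it vanishes for every $\tilde Q$. This proves \eqref{eq:skew} at every order in $w$.

Apply \eqref{eq:skew} to the pairs $(\sigma,\sigma)$, $(\sigma^2,\sigma)$, $(\sigma^2,\sigma^2)$, $(r,\sigma)$ and $(\sigma r,\sigma)$. Since $r(\pm1)=0$, we obtain
\begin{gather*}
\la r\ra=0,\qquad\la N\sigma^2\ra=-2\la\sigma r\ra,\qquad\la\sigma N\sigma^2\ra=0,\\
\la Nr\ra=0,\qquad\la N(\sigma r)\ra=-\tfrac12\la r^2\ra .
\end{gather*}
Integrating \eqref{eq:formal} now yields
\begin{equation}\label{eq:solv}
h\big(\tfrac43-w\la\sigma r\ra\big)=w\la(2\sigma^2+3b\sigma)r\ra+w^2\big[2\la\sigma N(\sigma r)\ra+\tfrac b2\la r^2\ra+b\la\sigma Nr\ra\big].
\end{equation}
Since $\la\sigma r_0\ra=-8/15$ and $\la\sigma^2r_0\ra=0$, we get $h_1=-6b/5$.

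\medskip\noindent\textbf{Step 3: Find the dependence on direction.}
The operator $N_0=D_0=P^2\partial_\sigma^2-2\sigma P\partial_\sigma$ does not involve $e$. By \eqref{eq:formal}, neither does $r_1$, and by \eqref{eq:solv}, neither does $h_2$. We have
\[
N_1=D_1+\kappa D_0^2,\qquad r_1=\tfrac12Q_1'+\kappa D_0^2\sigma,\qquad D_0^2\sigma=24\sigma P^2-8\sigma P .
\]
It follows that $Q_1$ and $N_1$ depend on $e$ only through $\kappa$, and that they are affine in $\kappa$. Their derivatives in $\kappa$ are
\[
p:=8P^3-4P^2,\qquad\dot N:=D_0^2+p\,\partial_\sigma^2+\tfrac12p'\partial_\sigma .
\]
The operator $\dot N$ preserves parity, satisfies \eqref{eq:skew}, and annihilates $\sigma$.

The order $w^2$ of \eqref{eq:formal} shows that $r_2$ also depends on $e$ only through an affine function of $\kappa$, with
\[
\partial_\kappa r_2=(2\sigma-b)\dot N\sigma^2 .
\]
By the order $w^3$ of \eqref{eq:solv}, the same is true of $h_3$, and
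\[
\tfrac43\partial_\kappa h_3=\la(4\sigma^3+4b\sigma^2-3b^2\sigma)\dot N\sigma^2\ra+2\la\sigma\dot N(\sigma r_0)\ra+b\la\sigma\dot Nr_0\ra .
\]
Let $Y:=\la\sigma^2\dot N\sigma^2\ra$. By parity, the first term on the right is $4bY$ and the second is zero. For the third, $\dot Nr_0=2\dot N\sigma^3$, and \eqref{eq:skew} for the pair $(\sigma^2,\sigma^3)$ gives $2\la\sigma\dot N\sigma^3\ra=-3Y$. Therefore
\[
\tfrac43\partial_\kappa h_3=bY .
\]

It remains to compute $Y$. From $D_0P^n=4n^2P^n-2n(2n+1)P^{n+1}$, we get
\[
D_0^2\sigma^2=-16P+120P^2-120P^3 .
\]
Also $2p+\sigma p'=16P-72P^2+64P^3$, so $\dot N\sigma^2=48P^2-56P^3$. Using $\la P^2\ra=16/15$, $\la P^3\ra=32/35$ and $\la P^4\ra=256/315$, we find
\[
Y=\la(1-P)(48P^2-56P^3)\ra=\frac{512}{315},\qquad\partial_\kappa h_3=\frac{128}{105}\,b .
\]
Define $g(w,b)$ as the value of $h_1w+h_2w^2+h_3w^3$ at $\kappa=1/2$. By \eqref{eq:kappa}, the value of this sum in direction $e$ is exactly the quantity $h_*(e)$ in \eqref{eq:hstar}.

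\medskip\noindent\textbf{Step 4: Truncate.}
Now replace $Q$ by $\sum_{n\le3}Q_nw^n=P^2(1+O(w))$, and take $h=h_*(e)$. Let $\Sigma$ solve $\Sigma'=\sqrt{Q(\Sigma)}$ with $\Sigma(0)=0$. For small $w$ we have $P(\Sigma)/2\le\Sigma'\le2P(\Sigma)$, and $\Sigma''=\frac12Q'(\Sigma)$. These give the stated bounds on $\Sigma$.

For a polynomial $f$, the tenth derivative of $f(\Sigma)$ is the bounded function $(D^5f)(\Sigma)$. Taylor's theorem therefore gives
\[
K[f(U)]=\Big(f+\sum_{j=1}^4\kappa_jw^jD^jf\Big)(U)+O(w^5),
\]
uniformly over polynomials of bounded degree with bounded coefficients. Since $K$ contracts the supremum norm, we may use this twice in succession. Up to an error $O(w^5)$, the quantity $\G(U(x),U)(x)$ is then $w$ times the left side of \eqref{eq:formal}, evaluated at $\sigma=U(x)$ with the truncated $Q$, $h$ and $N$. That expression is a polynomial whose coefficients of $w^0,\dots,w^3$ vanish. The bound $C_1w^5$ follows, uniformly in $b$ and $e$.\hfill$\square$

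\subsection{Proof of Lemma \ref{lem:barrier}}\label{sec:barrierproof}

We first record the monotonicity of $\G$. For $u$ and $U$ with values in $[-1,1]$, it is nonincreasing in $u$ and nondecreasing in $h$. Its derivative in $U$, in the direction $F$, is
\begin{equation}\label{eq:deriv}
K\big[(1+w(b-2u)KU-whu)F\big]+wK\big[(2-bu+bU-2uU)\,KF\big].
\end{equation}
The first coefficient is positive. The second is bilinear in $(u,U)$, and at the corners of $[-1,1]^2$ it takes the values $0$, $0$ and $4\pm2b$. It is therefore nonnegative on this square, and at least $-Cq$ on $[-1-q,1]^2$. In particular, $\G$ is nondecreasing in $U$ for values in $[-1,1]$. It is also Lipschitz in $(u,U)$ on bounded sets, with respect to the supremum norm.

The upper bound and the Lipschitz conditions in the definition of a barrier are immediate for both functions. It remains to check \eqref{eq:barrier}.

For (2), write $v:=V(x,t)$. Then $2v+h\ge\varepsilon$ and $1-v^2\ge q$. Under the hypotheses of \eqref{eq:barrier}, the properties above give
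\[
\G(u,U)(x)\ge\G(v,v)-C\rho=w(1-v^2)(2v+h)-C\rho\ge\eta-C\rho .
\]

For (1), monotonicity in $h$ allows us to assume that $h=h_*(e)+8q$, which is $O(w)$. Fix $t$, and write $V=W-q$, where $W$ is a translate of the front in Lemma \ref{lem:front}. The bounds on $\Sigma'$ and $\Sigma''$ give
\[
KW=W+O(w),\qquad K^2W=W+O(w),\qquad K(W\,KW)=W^2+O(w).
\]
Raising $h$ from $h_*(e)$ by $8q$ thus adds $8q(1-W^2)+O(qw)$ to the expression in braces in \eqref{eq:G}. Subtracting $q$ from both $u$ and $W$ adds a further $q(6W^2-2)+O(qw)$, and it leaves the term $KW-u$ unchanged. Since $8(1-W^2)+6W^2-2\ge4$ and $C_1w^5=wq/2$, we conclude for small $w$ that
\begin{equation}\label{eq:strict}
\G(V(x),V)(x)\ge3wq\qquad\text{for all }x .
\end{equation}

The function $V$ takes values below $-1$, so we truncate it. Let $V^+:=\max\{V,-1\}$. Then $0\le V^+-V\le q$, and \eqref{eq:deriv} gives
\[
\G(V(x),V^+)(x)\ge\G(V(x),V)(x)-Cwq^2\ge2wq .
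\]
Now let $u$ and $U$ be as in \eqref{eq:barrier}. Then $U\ge V^+-\rho$. Also $V(x)\ge u-\rho\ge-1-\rho$, so $V^+(x)-V(x)\le\rho$. Monotonicity on $[-1,1]$ and the Lipschitz property yield
\[
\G(u,U)(x)\ge\G(V(x),V^+)(x)-C\rho\ge2wq-C\rho\ge\eta-C\rho .\tag*{$\square$}
\]

\subsection{Proof of Lemma \ref{lem:clear}}\label{sec:clearproof}

We write $\xi$ for $\xi^\cR$ throughout. The proof has three steps.

\medskip\noindent\textbf{Step 1: Compute the drift of a cell.}
Let $M$ be large in terms of $\theta$. Every cell then contains $(1+o(1))(\theta M)^d$ sites. The cells cut by the boundary of a neighborhood make up a fraction $O(\theta)$ of it. Hence $kf=K\bar f+O(\theta)$ for every $f$ bounded by 2. Moreover, $K$ maps such functions to functions with Lipschitz constant at most $C$. Applying these facts twice, with $U:=\bar\xi$, we find that for every site $x$ in a cell $\Delta$,
\begin{align*}
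(B_+-B_-)(x)&=\big[KU+w(2K^2U+bK(U\,KU)+h)\big](x_\Delta)+O(\theta),\\
(B_++B_-)(x)&=\big[1+w(2K(U\,KU)+bK^2U+hKU)\big](x_\Delta)+O(\theta).
\end{align*}
The drift of $\xi(x)$ is $[B_+-B_--\xi(x)(B_++B_-)]/Z(x)$, and $Z$ varies by $O(\theta)$ over a cell. For $\Delta\subseteq\cR$, the drift of $\bar\xi(\Delta)$ is therefore
\begin{equation}\label{eq:drift}
\G(\bar\xi(\Delta),\bar\xi)(x_\Delta)/Z_\Delta+O(\theta)\qquad\text{for some }Z_\Delta\in[1/2,2].
\end{equation}

\medskip\noindent\textbf{Step 2: Stay above the barrier.}
Set $\Gamma_\Delta(s):=\bar\xi_s(\Delta)-V(x_\Delta,s)$. Let $S$ be the first time at which $\Gamma_\Delta\le0$ for some cell. Cells outside $\cR$ always have $\Gamma_\Delta\ge q$.

Before time $S$, we have $\bar\xi_s\ge V(\cdot,s)-\sqrt d\,\theta$ everywhere. If in addition $\Gamma_\Delta(s)\le\theta$, then by \eqref{eq:barrier} and \eqref{eq:drift}, the drift of $\Gamma_\Delta$ is at least $\eta/2-\eta/4-C\theta$. Fix $\theta\le\min\{q,\varepsilon\}/4$ so small that this is at least $\eta/8$.

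Let $n$ be the number of sites in $\Delta$. The process $\Gamma_\Delta$ has jumps $\pm2/n$ at total rate at most $2n$. For $0<\alpha\le1$, consider $F:=\exp(-\alpha n\Gamma_\Delta)$ before time $S$.
\begin{itemize}
\item When $\Gamma_\Delta\le\theta$, its drift is at most $(-\alpha\eta/8+C\alpha^2)nF$. We fix $\alpha$ so that this is nonpositive.
\item When $\Gamma_\Delta>\theta$, its drift is at most $Cne^{-\alpha n\theta}$.
\end{itemize}
Consequently $\E F(S\wedge t)\le(1+Cnt)e^{-\alpha n\theta}$. On $\{S\le t\}$, some cell has $F(S)\ge1$. Summing over the at most $(L^2/\theta)^d$ cells in $\cR$ gives $\P(S\le t)=o(1)$.

\medskip\noindent\textbf{Step 3: Remove the remaining players.}
Fix a site $x_0$ with $\|x_0\|\le L$, and set
\[
\psi(x):=e^{-q\|x-x_0\|},\qquad\Psi_s:=\sum_x\psi(x)1_{\{\xi_s(x)=-1\}} .
\]
Attribute each birth to its parent. The drift of $\Psi$ is then at most
\begin{equation}\label{eq:weighted}
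\sum_{y:\,\xi(y)=-1}\psi(y)\Big[e^q\phi(y)\max_{x\in\mathcal N(y)}\frac1{Z(x)}-\frac{B_+(y)}{Z(y)}\Big].
\end{equation}
Suppose that $s\in[t-L,t]$, $s<S$ and $\|y-x_0\|\le2L$. All cell averages within distance 4 of $y$ are then at least $1-2q$. For a $-1$ player at $y$, Step 1 gives
\[
\phi(y)=a(-,+)+O(q),\qquad B_+(y)=a(+,+)+O(q),
\]
and $Z=Z_0+O(q)$ on $\mathcal N(y)\cup\{y\}$. Here $Z_0=1$ under birth-death updating and $Z_0=a(+,+)$ under death-birth updating. Since $q=O(w^4)$, the bracket in \eqref{eq:weighted} is
\[
-2w(2+h)/Z_0+O(q)\le-w
\]
when $w_0$ is small.

For all other $y$, the bracket is at most $C$. Their total weight is at most $C'M^de^{-qL}$, where $C'$ does not depend on $M$. Also $\Psi_s\le C'M^d$ for all $s$. Integrating the drift inequality over $[t-L,t]$, and enlarging $C'$, we obtain
\[
\P(\xi_t(x_0)=-1,\ S>t)\le\E[\Psi_t1_{\{S>t\}}]\le C'M^d(e^{-wL}+e^{-qL}).
\]
Since $L\ge(\log M)^2$, the sum of this bound over the $O((ML)^d)$ choices of $x_0$ is $o(1)$.\hfill$\square$

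\subsection{Proof of Lemma \ref{lem:block}}\label{sec:blockproof}

By translation, it suffices to treat $(x,n)=(0,0)$. Let $\cR$ be the union of the blocks $y$ with $\|y\|\le\Lambda$. Start $\xi^\cR$ from $+1$ on the blocks in $H_e$ and from $-1$ on the rest of $\cR$. Let $G_e(0,0)$ be the event that
\begin{itemize}
\item the dual of block 0 from time $T$ stays in $\cR$, and
\item block 0 is clean in $\xi^\cR_T$.
\end{itemize}
Property (1) is clear. On the first of these events, the true process on block 0 at time $T$ agrees with the frozen process that has the same initial values in $\cR$. Property (3) then follows from monotonicity.

The first event has probability $1-o(1)$ by \eqref{eq:cone}. For the second, use the barrier in Lemma \ref{lem:barrier}(1) with
\[
z_0:=-\sqrt{6w}\,(3+\sqrt d)L .
\]
Every point $x\in\cR$ with $x\cdot e\ge(1+\sqrt d)L$ lies in a block of $H_e$. A cell contained in this half-space therefore has $\bar\xi_0=1\ge V+\theta$. At the center of any other cell, the argument of $\Sigma$ at time 0 is at most $-\sqrt{6w}\,L$. For large $M$, this gives $V\le-1-q/2\le\bar\xi_0-\theta$.

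On $[-4L,4L]^d\times[T-L,T]$, the argument of $\Sigma$ is at least
\[
-(3+5\sqrt d)L+c(\tau-1)L\ge L ,
\]
so $V\ge1-2q$ there for large $M$. Lemma \ref{lem:clear} now proves (2).\hfill$\square$

\subsection{Proof of Lemma \ref{lem:moment}}\label{sec:momentproof}

Let $p_n(x)$ be the probability that block $x$ is dirty at time $nT$. Let $\varrho(v)$ be the probability that the dual of block 0 meets block $v$ within time $T$.

If block $x$ is dirty at time $(n+1)T$, then one of the following holds:
\begin{itemize}
\item some block of $x+H_e$ is dirty at time $nT$;
\item $G_e(x,n)$ fails, and the dual of block $x$ meets a block that is dirty at time $nT$.
\end{itemize}
The updates after time $nT$ are independent of $\xi_{nT}$, so
\begin{equation}\label{eq:linear}
p_{n+1}(x)\le\sum_v\big(1_{\{v\in H_e\}}+\min\{\delta_M,\varrho(v)\}\big)\,p_n(x+v).
\end{equation}
Choose $\lambda\geq1$ with $(2\Lambda+1)^de^{-\lambda}\le e^{-2}$. By \eqref{eq:cone}, we have $\varrho(v)\le e^{-L\|v\|/2}$ for $\|v\|\ge\Lambda$. Thus $\sum_v\min\{\delta_M,\varrho(v)\}e^{\lambda|v|}=o(1)$. For large $M$, it follows that
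\[
\sum_v\big(1_{\{v\in H_e\}}+\min\{\delta_M,\varrho(v)\}\big)e^{-\lambda v\cdot e}\le2e^{-2}\le e^{-1}.
\]
The hypothesis gives $p_0(y)\le\exp(\lambda\ell-\lambda(y-x)\cdot e)$ for all $y$. By \eqref{eq:linear} and induction,
\[
p_n(y)\le\exp\big(\lambda\ell-\lambda(y-x)\cdot e-n\big).
\]
Taking $y=x$ proves the first claim.

For the second claim, let $y_0$ be an initially dirty block, if there is one. Given $x$, choose the sign of the admissible direction so that $(y_0-x)\cdot e\le0$. Then the first claim applies with $\ell=r$.\hfill$\square$

\subsection{Proof of Lemma \ref{lem:stable}}\label{sec:stableproof}

Suppose first that the initially dirty blocks form a finite set of diameter $r$. We apply Lemma \ref{lem:moment} to the blocks within distance $\Lambda n$ of this set, and \eqref{eq:cone} to all other blocks. The expected number of dirty blocks at time $nT$ then tends to zero. Since the all $+1$ state is absorbing, the $-1$ players die out almost surely.

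For i.i.d.\ initial strategies, we proceed in three steps. Fix an integer
\[
J\ge2+\lambda\sqrt d\,(2\Lambda+3),
\]
and put $n_j:=n_0J^j$, where $n_0$ is chosen below. Tile $\Z^d$ by nested \emph{level-$j$ cubes} of side $n_j$ blocks. Let $\pi_j$ be the probability that a given level-$j$ cube contains a dirty block at time $n_jT$. By \eqref{eq:cone}, the probability that the dual of such a cube travels a distance of $\Lambda n_j$ blocks within time $n_jT$ is at most $\beta_j:=n_j^de^{-n_j}$.

\medskip\noindent\textbf{Step 1: Derive a recursion.}
Consider two level-$j$ cubes at supremum distance greater than $2\Lambda n_j$. If neither dual travels $\Lambda n_j$ blocks, then their states are determined by disjoint sets of initial strategies and updates. Both cubes therefore contain a dirty block at time $n_jT$ with probability at most $\pi_j^2+2\beta_j$.

Now fix a level-$(j+1)$ cube. Its $\Lambda n_{j+1}$-neighborhood consists of $A:=((2\Lambda+1)J)^d$ level-$j$ cubes. Except with probability $A^2(\pi_j^2+2\beta_j)$, the dirty blocks in this neighborhood at time $n_jT$ have Euclidean diameter at most $r_j:=\sqrt d\,(2\Lambda+3)n_j$.

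At that time, replace the configuration outside the neighborhood by $+1$. This changes the state of our cube at time $n_{j+1}T$ with probability at most $\beta_{j+1}$. In the modified process, Lemma \ref{lem:moment} shows that each block is dirty at time $n_{j+1}T$ with probability at most
\[
\exp\big(\lambda r_j-(J-1)n_j\big)\le e^{-n_j}.
\]
We conclude that
\begin{equation}\label{eq:recursion}
\pi_{j+1}\le A^2\pi_j^2+2A^2\beta_j+\beta_{j+1}+n_{j+1}^de^{-n_j}.
\end{equation}
Choose $n_0$, independently of $M$, so that for every $j$ the last three terms sum to at most $\frac14A^{-2}\exp(-2^{j+1})$.

\medskip\noindent\textbf{Step 2: Start the recursion.}
Let $\cR$ be the union of the blocks $y$ with $\|y\|\le\Lambda n_0$. Use the barrier in Lemma \ref{lem:barrier}(2), which equals $1-q$ from time $2/c$ onward. Since $m\ge-h/2+\varepsilon$ and $\theta\le\varepsilon/4$, Hoeffding's inequality shows that the initial condition of Lemma \ref{lem:clear} holds with probability $1-o(1)$.

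That lemma with $t=n_0T$, together with \eqref{eq:cone}, shows that block 0 is clean at time $n_0T$ with probability $1-o(1)$. By translation invariance, $\pi_0=o(1)$. For large $M$, induction in \eqref{eq:recursion} gives
\[
\pi_j\le\tfrac12A^{-2}\exp(-2^j),\qquad j\ge0 .
\]

\medskip\noindent\textbf{Step 3: Fill in the intermediate times.}
Fix a site, and consider the level-$(j+1)$ cube that contains it. Suppose that the $\Lambda n_{j+1}$-neighborhood of this cube is clean at time $n_jT$. Suppose also that the dual of the cube from time $n_{j+1}T$ stays in that neighborhood. Since dual paths may ignore arrows, the same is true of the duals started at earlier times. The site therefore holds $+1$ throughout $[n_jT,n_{j+1}T]$.

The probability that this fails is at most $A\pi_j+\beta_{j+1}$, which is summable. The Borel--Cantelli lemma completes the proof.\hfill$\square$

\subsection{Proof of Lemma \ref{lem:invade}}\label{sec:invadeproof}

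Let $r$ be large, and set
\[
\Lambda_1:=\sqrt d\,\Lambda,\qquad n:=\Big\lfloor\frac{r}{4\lambda\Lambda_1^2}\Big\rfloor,\qquad r':=r+\frac n{4\lambda}.
\]
Consider a block $x$ with $|x|\le r'$. By \eqref{eq:cone}, except with probability $e^{-n}$, its dual over a period $nT$ stays within Euclidean distance $\Lambda_1n\le r/4$ of $x$. If $|x|\le r/2$, block $x$ then remains clean throughout $[0,nT]$.

If $|x|>r/2$, take $e:=-x/|x|$. Any $y$ with $|y-x|\le\Lambda_1n$ and $(y-x)\cdot e>n/(2\lambda)$ satisfies
\[
|y|\le|x|-(y-x)\cdot e+\frac{|y-x|^2}{2|x|}\le r'-\frac n{2\lambda}+\frac{\Lambda_1^2n^2}{r}\le r ,
\]
so block $y$ is initially clean. Make all blocks at distance greater than $\Lambda_1n$ from $x$ clean as well, and apply Lemma \ref{lem:moment} with $\ell=n/(2\lambda)$. In the original process, block $x$ is then dirty at time $nT$ with probability at most $e^{-n/2}+e^{-n}$.

Thus, except with probability $Cr^de^{-n/2}$, the ball of radius $r'$ is clean at time $nT$, and the ball of radius $r/2$ stays clean in the meantime. We repeat this step using the Markov property. The radii grow geometrically, so the sum of the error probabilities tends to zero as the initial radius tends to infinity. If no error occurs, every site eventually holds $+1$ forever.\hfill$\square$

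\begin{thebibliography}{99}

\bibitem{BeGr} C. H. Bennett and G. Grinstein, \emph{Role of irreversibility in stabilizing complex and nonergodic behavior in locally interacting discrete systems}, Phys. Rev. Lett. \textbf{55} (1985), 657--660.

\bibitem{BG} M. Bramson and D. Griffeath, \emph{On the Williams--Bjerknes tumour growth model I}, Ann. Probab. \textbf{9} (1981), 173--185.

\bibitem{CDP} J. T. Cox, R. Durrett and E. A. Perkins, \emph{Voter model perturbations and reaction diffusion equations}, Ast\'erisque \textbf{349} (2013).

\bibitem{D09} R. Durrett, \emph{Coexistence in stochastic spatial models}, Ann. Appl. Probab. \textbf{19} (2009), 477--496.

\bibitem{D14} R. Durrett, \emph{Spatial evolutionary games with small selection coefficients}, Electron. J. Probab. \textbf{19} (2014); arXiv:1406.5876.

\bibitem{DL} R. Durrett and S. Levin, \emph{The importance of being discrete (and spatial)}, Theor. Popul. Biol. \textbf{46} (1994), 363--394.

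\bibitem{DN} R. Durrett and C. Neuhauser, \emph{Particle systems and reaction-diffusion equations}, Ann. Probab. \textbf{22} (1994), 289--333.

\bibitem{E} G. Ellison, \emph{Learning, local interaction, and coordination}, Econometrica \textbf{61} (1993), 1047--1071.

\bibitem{EL14} S. Evilsizor and N. Lanchier, \emph{Evolutionary games on the lattice: best-response dynamics}, Electron. J. Probab. \textbf{19} (2014); arXiv:1310.5192.

\bibitem{EL16} S. Evilsizor and N. Lanchier, \emph{Evolutionary games on the lattice: death-birth updating process}, Electron. J. Probab. \textbf{21} (2016); arXiv:1506.07233.

\bibitem{FM} P. C. Fife and J. B. McLeod, \emph{The approach of solutions of nonlinear diffusion equations to travelling front solutions}, Arch. Ration. Mech. Anal. \textbf{65} (1977), 335--361.

\bibitem{FSS} L. R. Fontes, R. H. Schonmann and V. Sidoravicius, \emph{Stretched exponential fixation in stochastic Ising models at zero temperature}, Comm. Math. Phys. \textbf{228} (2002), 495--518.

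\bibitem{HKR} S.-H. Hwang, M. Katsoulakis and L. Rey-Bellet, \emph{Deterministic equations for stochastic spatial evolutionary games}, Theor. Econ. \textbf{8} (2013), 829--874.

\bibitem{L15} N. Lanchier, \emph{Evolutionary games on the lattice: payoffs affecting birth and death rates}, Ann. Appl. Probab. \textbf{25} (2015), 1108--1154.

\bibitem{Lig} T. M. Liggett, \emph{Interacting Particle Systems}, Springer, 1985.

\bibitem{LSS} T. M. Liggett, R. H. Schonmann and A. M. Stacey, \emph{Domination by product measures}, Ann. Probab. \textbf{25} (1997), 71--95.

\bibitem{LGE} D.-J. Liu, X. Guo and J. W. Evans, \emph{Quadratic contact process: phase separation with interface-orientation-dependent equistability}, Phys. Rev. Lett. \textbf{98} (2007), 050601.

\bibitem{SST} J. M. Swart, R. Szab\'o and C. Toninelli, \emph{Peierls bounds from Toom contours}, arXiv:2202.10999.

\bibitem{T} A. L. Toom, \emph{Stable and attractive trajectories in multicomponent systems}, in Multicomponent Random Systems, Dekker, 1980, 549--575.

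\end{thebibliography}

\end{document}
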